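\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\ddb}{i\partial\bar{\partial}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mcor}[mtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\setlist{leftmargin=*}
\numberwithin{equation}{section}

\begin{document}
\title[Expanding K\"ahler-Ricci solitons without curvature assumptions]{Classification of expanding gradient K\"ahler-Ricci solitons without curvature assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

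\begin{abstract}
We show, with no hypothesis on the curvature, that the K\"ahler-Ricci flow of a complete expanding gradient K\"ahler-Ricci soliton comes out of a conical current $\ddb q$, and that this current determines the metric. We then classify the solitons with proper potential: they correspond bijectively to the homogeneous plurisubharmonic functions $q$ satisfying an explicit integrability condition. This extends the structure theorem and the classification of Conlon, Deruelle, and Sun, which assume quadratic curvature decay with derivatives. On $\C^n$ we also remove the properness assumption, and find that the complete solitons with a given positive diagonal soliton vector field correspond to those $q$ for which $\{q<1\}$ has finite volume. Finally, we construct a complete expanding gradient K\"ahler-Ricci soliton with proper potential on a simply connected complex surface of infinite topological type.
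\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Let $(M,J)$ be a connected complex manifold of dimension $n$. An \emph{expanding gradient K\"ahler-Ricci soliton}, or \emph{expander}, is a triple $(M,g,X)$ consisting of a K\"ahler metric $g$, with K\"ahler form $\omega$ and Ricci form $\rho_\omega$, and a real holomorphic vector field $X=\nabla^gf$ such that
\begin{equation}\label{soliton}
\rho_\omega+\omega=\ddb f.
\end{equation}
We normalise the \emph{soliton potential} $f$ by $\Delta_\omega f+\frac12|X|_g^2=f$, where $\Delta_\omega=\frac12\Delta_g$. If $g$ is complete, then so is $X$. We write $V=\frac12X$ and denote the flow of $V$ by $\Phi_s$. Then
\[
\omega(t)=t\,\Phi_{-\log t}^*\omega,\qquad t>0,
\]
solves the K\"ahler-Ricci flow $\partial_t\omega(t)=-\rho_{\omega(t)}$.

Conlon, Deruelle, and Sun \cite[Theorem A]{CDS} proved that a complete expander whose curvature decays quadratically with all derivatives lives on a resolution of a K\"ahler cone, to which it is asymptotic. Combining this with \cite{CD20}, they showed that a K\"ahler cone with smooth link arises in this way if and only if its canonical model is smooth, and that the soliton is then unique among those with the same decay \cite[Corollary B]{CDS}. They also treated shrinking solitons. For these, the curvature assumptions have since been removed: see Sun-Zhang \cite{SZ} for the algebraic structure, Conlon-Deruelle \cite{CD26a,CD26b} and Esparza-Zhang \cite{EZ} for uniqueness, and Li-Zhang \cite{LZ} for tangent cones.

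Less is known for expanders. In real dimension two they have been classified by Peachey-Topping \cite{PT} in terms of their initial measures, and that result is the model for ours. Deruelle \cite{Der} constructed expanders out of positively curved cones. Related uniqueness theorems for flows are due to L.~Chen \cite{Chen} in the asymptotically conical setting, to Flower-Lee-Schulze \cite{FLS} for non-negative sectional curvature, and to Huang-Peng \cite{HP} for instantaneously complete Chern-Ricci flows under conditions on the initial form. Ganguly \cite{Gan} relates complete expanding K\"ahler-Ricci solitons to Steinness, using flows on exhausting domains that start from smooth plurisubharmonic data. Our existence results should be compared with that paper when $M$ is Stein.

In this article we allow arbitrary curvature, arbitrarily rough cones, and arbitrary topology, and we obtain conditions for existence that are both necessary and sufficient.

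\subsection{Main results}

\subsubsection{General structure theorem}
A \emph{cone potential} on $(M,X)$ is a plurisubharmonic (psh) function $q\geq0$ that is invariant under the flow of $JX$ and satisfies $q\circ\Phi_s=e^sq$. The basic example is $q=\frac12r^2$ on a resolution of a K\"ahler cone with $X=r\partial_r$. In general $q$ may be discontinuous and may vanish along unbounded orbits. Its vanishing at $x\in M$ is measured by
\[
c_x(q):=\sup\{c\geq0: q^{-c}\text{ is integrable near }x\}\in[0,\infty].
\]

\begin{mtheorem}[General structure theorem]\label{A}
Let $(M,g,X)$ be a complete expander. Then:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $e^{-s}f\circ\Phi_s$ decreases to a cone potential $q_g$ as $s\to\infty$, and $\omega(t)\to\ddb q_g$ in the sense of currents as $t\to0^+$;
\item $c_x(q_g)\geq f(x)$ for all $x\in M$;
\item if $(M,g',X')$ is a complete expander on the same complex manifold with $\ddb q_{g'}=\ddb q_g$, then $g'=g$.
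\end{enumerate}
\end{mtheorem}

For $X=X'=0$, part (c) is the uniqueness of complete K\"ahler-Einstein metrics of negative scalar curvature.

\subsubsection{Classification of expanders with proper potential}
For a smooth positive volume form $\mu$ on $M$, set
\[
\omega_\mu:=\ddb\log\mu,\qquad f_\mu:=\frac{\mathcal{L}_V\mu}{\mu}.
\]
We call $\mu$ \emph{positively curved} if $\mathcal{L}_{JX}\mu=0$ and $\omega_\mu>0$. A \emph{polarised pair} $(M,X)$ is a non-compact complex manifold with a complete real holomorphic vector field that admits a positively curved $\mu_0$ for which $f_0:=f_{\mu_0}$ is proper and bounded below. A cone potential $q$ on a polarised pair is \emph{admissible} if
\[
c_x(q)\geq f_0(x)\quad\text{whenever }X(x)\neq0.
\]
This condition does not depend on $\mu_0$ (Lemma \ref{pairs}).

\begin{mtheorem}[Classification of expanders]\label{B}
If $(M,g,X)$ is a complete non-compact expander with proper potential, then $(M,X)$ is a polarised pair. Conversely, for every polarised pair $(M,X)$, the map $g\mapsto q_g$ is a bijection from the set of complete expanders $(M,g,X)$ with proper potential onto the set of admissible cone potentials.
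\end{mtheorem}

\subsubsection{Applications}
We first return to the setting of \cite{CDS}. A resolution $\pi:M\to C_0$ of a K\"ahler cone is its \emph{canonical model} if $K_M$ is $\pi$-ample. We denote the apex of $C_0$ by $o$ and its radial function by $r$.

\begin{mcor}[Expanders on canonical models]\label{C}
Let $n\geq2$.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item Let $(M,g,X)$ be a complete non-compact expander with $\Ric(g)\geq-(1-\epsilon)g$ outside a compact set for some $\epsilon>0$. Then $f$ is proper, and $M$ is the canonical model $\pi:M\to C_0$ of a K\"ahler cone, with $d\pi(X)=r\partial_r$.
\item Let $\pi:M\to C_0$ be a smooth canonical model and let $X$ be the lift of $r\partial_r$. Then the complete expanders $(M,g,X)$ with proper potential correspond bijectively to the cone potentials $q\not\equiv0$ on $C_0\setminus\{o\}$ such that all Lelong numbers of $\log q$ vanish.
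\item In the situation of \textnormal{(b)}, every complete expander $(M,g,X)$ with $q_g$ smooth and strictly psh on $C_0\setminus\{o\}$ has quadratic curvature decay with derivatives.
\end{enumerate}
\end{mcor}

The solitons classified in \cite[Corollary B]{CDS} are those of part (c). Part (a) fails for $\epsilon=0$, as the product of the Gaussian expander with a compact K\"ahler-Einstein manifold shows.

On $\C^n$, we do not need the potential to be proper.

\begin{mtheorem}[Expanders on $\C^n$]\label{D}
Let $a_1,\ldots,a_n>0$, and let $X$ be the vector field on $\C^n$ with $\Phi_s(y)=(e^{a_1s/2}y_1,\ldots,e^{a_ns/2}y_n)$. Then $g\mapsto q_g$ is a bijection from the set of all complete expanders $(\C^n,g,X)$ onto the set of cone potentials $q$ for which $\{q<1\}$ has finite Lebesgue measure.
\end{mtheorem}

Thus the complete expanders whose soliton vector field is the Euler field are parametrised by the balanced pseudoconvex domains of finite volume. For example, on $\C^2$ the function $|y_1|^{2\alpha}|y|^{2-2\alpha}$, $0\leq\alpha\leq1$, comes from a complete expander exactly when $\alpha<\frac12$, and by Corollary \ref{C} the potential is proper only when $\alpha=0$.

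It is asked in \cite[Section 7.2]{CDS} whether complete expanding or shrinking gradient K\"ahler-Ricci solitons are quasi-projective. Shrinkers are \cite{SZ}, and their potential is automatically proper. For expanders, some assumption is needed to exclude examples such as complex hyperbolic space. Properness of the potential turns out not to be enough.

\begin{mcor}[An expander of infinite topological type]\label{E}
There is a complete expander with proper potential on a simply connected complex surface with infinite second Betti number. In particular, this surface is not quasi-projective.
\end{mcor}

\subsection{Outline of paper}
In Section \ref{prelim} we rewrite \eqref{soliton} as an equation for a volume form and prove a Schwarz lemma for it. Theorem \ref{A} is proved in Section \ref{proofA}. The uniqueness proof combines a barrier with the shift in time used for compact flows by Guedj-Zeriahi \cite{GZ} and Di Nezza-Lu \cite{DL}, in whose work vanishing Lelong numbers also appear as the condition for smoothing. As in Topping's theorem on surfaces \cite{Top}, the logarithmic nonlinearity makes growth assumptions unnecessary.

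Theorem \ref{B} is proved in Section \ref{proofB}. There is no asymptotic model to perturb. We instead solve a penalised equation on symplectic cuts \cite{Ler} of $M$, where the penalty term encodes $q$. The main estimate is the lower bound of Proposition \ref{lower}. It forces the soliton potential to be proper, so that the potential can serve as a cut-off function in the second order estimate. The applications are derived in Section \ref{applications}, and Section \ref{conclusion} lists some open problems.

\section{Preliminaries}\label{prelim}

\subsection{Positively curved volume forms}
The definitions give
\begin{equation}\label{basic}
\log\frac{\Phi_s^*\mu}{\mu}=\int_0^sf_\mu\circ\Phi_\sigma\,d\sigma,\qquad f_{e^u\mu}=f_\mu+Vu,\qquad\mathcal{L}_V\omega_\mu=\ddb f_\mu.
\end{equation}
In particular, the value of $f_\mu$ at a zero of $X$ does not depend on $\mu$. When $\mu$ is positively curved, we write $\omega=\omega_\mu$, $f=f_\mu$, and $\Delta_V=\Delta_\omega+V$, and we let $g$ be the metric of $\omega$.

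\begin{lemma}\label{identities}
Let $\mu$ be positively curved and define $\Psi$ by $\mu=e^{f+\Psi}\omega^n$. Then $X=\nabla^gf$, so that $Vf=\frac12|\nabla f|^2$, and
\[
\Delta_Vf=f-V\Psi,\qquad\Delta_V(Vf)\geq Vf-VV\Psi.
\]
\end{lemma}

\begin{proof}
Where $X\neq0$, choose holomorphic coordinates $(\tau,y)$ with $V=\partial/\partial\operatorname{Re}\tau$, and let $e^\phi$ be the density of $\mu$. Since $\phi$ does not depend on $\operatorname{Im}\tau$, we have $f=2\phi_\tau$. Hence $\nabla^{1,0}f=2\partial_\tau$, that is, $\nabla f=X$. This extends to $M$ by continuity, the case $X\equiv0$ being trivial. Applying $\mathcal{L}_V$ to $\mu=e^{f+\Psi}\omega^n$ gives the formula for $\Delta_Vf$. The weighted Bochner formula reads
\begin{equation}\label{bochner}
\Delta_V|\nabla v|^2=|\nabla^2v|^2+2\langle\nabla\Delta_Vv,\nabla v\rangle+(\Ric-\nabla^2f)(\nabla v,\nabla v).
\end{equation}
Here $\rho_\omega-\ddb f=-\omega+\ddb\Psi$ and $\ddb\Psi(X,JX)=2VV\Psi$. Taking $v=f$, we obtain $\Delta_V(Vf)=\frac12|\nabla^2f|^2+Vf-VV\Psi$.
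\end{proof}

Let $\B\subset\C^n$ be the unit ball, and let $\nu$ be the constant multiple of $(1-|y|^2)^{-n-1}dy$ with $(\ddb\log\nu)^n=\nu$, where $dy$ is Lebesgue measure. A \emph{test map} is a holomorphic map $h$ from a neighbourhood of $\overline{\B}$ to $M$ whose Jacobian is not identically zero. We put $K_h=h(\overline{\B})$. The following is a variant of the Ahlfors-Schwarz lemma.

\begin{lemma}\label{schwarz}
Suppose that $X$ is complete, and let $\mu=e^{f+\Psi}\omega^n$ be positively curved with $\Psi\geq0$. Then for every test map $h$,
\[
\log\frac{h^*\mu}{\nu}\leq\limsup_{s\to\infty}\,e^{-s}\sup_{K_h}\log\frac{\Phi_s^*\mu}{\mu}+\int_0^\infty e^{-s}\sup_{\Phi_s(K_h)}\Psi\,ds.
\]
\end{lemma}

\begin{proof}
The function $m(s)=\max_\B\log(h^*\Phi_s^*\mu/\nu)$ is locally Lipschitz. At a point $y$ realising the maximum, $h^*\Phi_s^*\omega\leq\ddb\log\nu$, so that $h^*\Phi_s^*\omega^n\leq\nu$. Hence $m(s)\leq(f+\Psi)(\Phi_s(h(y)))$. If $m$ is differentiable at $s$, then $m'(s)=f(\Phi_s(h(y)))$. Thus $m'\geq m-\sup_{\Phi_s(K_h)}\Psi$ almost everywhere. Multiply by $e^{-s}$, integrate, and use $m(s)\leq m(0)+\sup_{K_h}\log(\Phi_s^*\mu/\mu)$.
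\end{proof}

\subsection{Expanders}
If $(M,g,X)$ is an expander, then $JX$ is Killing and $\mu=e^f\omega^n$ is positively curved with $\omega_\mu=\omega$. By Lemma \ref{identities}, $f_\mu-f$ is constant, and our normalisation says that $f=f_\mu$. Expanders are therefore the same as positively curved solutions of
\begin{equation}\label{MA}
\mu=e^{f_\mu}\omega_\mu^n.
\end{equation}
A complete expander has scalar curvature $R_g\geq-2n$ \cite[Theorem 3]{PRS}. Since $\Delta_\omega f=n+\frac12R_g$, this gives
\begin{equation}\label{gradf}
0\leq Vf\leq f.
\end{equation}
In particular, $|X|$ grows at most linearly, which is why $X$ is complete.

\subsection{Plurisubharmonic functions}
If $q\not\equiv0$ is a cone potential, then $\log q$ is psh. Indeed, in the coordinates used above, $q=e^{\operatorname{Re}\tau}q(0,y)$, and this expression is psh for all $\tau\in\C$. So $e^{\operatorname{Re}l(y)}q(0,y)$ is psh for every linear function $l$, which is Rad\'o's criterion for $\log q(0,\cdot)$ to be psh. At a zero of $X$ we have $\log q=-\infty$, and the submean inequality is trivial.

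We use the following known results. In the first two, $q\not\equiv0$ is any function with $\log q$ psh.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} (Demailly's approximation; see \cite[Theorem 4.2 and its proof]{DK}.) For each point $x$ and each $k\in\mathbb{N}$, there are finitely many holomorphic functions $\sigma_j$ near $x$ such that $q^k\leq\sum|\sigma_j|^2$ and $q^{-k}\sum|\sigma_j|^2$ is integrable near $x$.
\item\label{P2} We have $c_x(q)=\infty$ if and only if the Lelong number of $\log q$ at $x$ is zero \cite{Sko}. If $c>0$ and $q^{-c}$ is integrable near $x$, then $c_x(q)>c$ \cite{Ber}.
\item\label{P3} (\cite{BT}.) If $\phi_1,\phi_2$ are locally bounded psh functions on an open set $\Omega\subset\C^n$ and $U=\{\phi_1<\phi_2\}\Subset\Omega$, then $\int_U(\ddb\phi_2)^n\leq\int_U(\ddb\phi_1)^n$.
\item\label{P4} (\cite{Kol}.) If $0\leq H\in L^p(\B)$ with $p>1$, then there is a continuous psh function $v$ with $(\ddb v)^n=H\,dy$ and $-A\leq v\leq0$, where $A$ depends only on $n$, $p$, and a bound for $\|H\|_{L^p}$.
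\item\label{P5} (\cite{Wang}.) Smooth psh solutions of $\det(\phi_{j\bar k})=e^F$ on $\B$ satisfy interior $C^{2,\beta}$-estimates, for some $\beta>0$, in terms of $\sup|\phi|$, $\sup\Delta\phi$, and a H\"older norm of $F$.
\end{enumerate}
In our applications of \ref{P5}, $F$ is $\phi-V\phi$ plus a function with fixed smooth bounds. Bounds on $\phi$ and $\Delta\phi$ then give an interior H\"older bound on $F$. So \ref{P5} and Schauder theory give interior estimates of all orders.

\subsection{Polarised pairs}
Let $(M,X)$ be a polarised pair, fix $\mu_0$, and put $\omega_0=\omega_{\mu_0}$. The field $JX$ is tangent to the compact level sets of $f_0$. Its flow consists of holomorphic isometries of $\omega_0$ fixing the minima of $f_0$, so the closure of this flow is a compact torus $T$. Cone potentials are $T$-invariant, by upper semi-continuity. For a regular value $z>\min f_0$, set
\[
\Sigma_z=f_0^{-1}(z),\qquad M_z=\bigcup_{s\in\R}\Phi_s(\{f_0<z\}).
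\]
We say that $z$ is \emph{good} for $q$ if $c_x(q)>z$ for all $x\in\Sigma_z$.

\begin{lemma}\label{pairs}
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item Every backward orbit of $\Phi$ converges to a zero of $X$. The minimum set of $f_0$ is a connected compact complex submanifold, and the points whose backward orbits converge to it form a dense open set. In particular, $M_z$ is dense in $M$.
\item If $\mu$ is positively curved on $M$ or on $M_z$, then $f_\mu\geq0$.
\item Admissibility does not depend on $\mu_0$. If $q$ is admissible, then every regular value $z>\min f_0$ is good for $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The proper function $f_0$ is Morse-Bott, with complex critical manifolds of even index \cite{Fra}. Hence backward orbits converge. The points that flow back to critical manifolds of positive index form a closed, locally finite union of submanifolds of real codimension at least two. Its complement is dense and connected, and is the disjoint union of the open basins of the critical manifolds of index zero. So there is only one of these.

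(ii) At a minimum point of $f_0$ we have $f_0=\operatorname{div}V=\Delta_{\omega_0}f_0\geq0$. The function $f_\mu$ is non-decreasing along orbits and agrees with $f_0$ at their backward limits.

(iii) Let $\ell(x)=\lim_{s\to\infty}f_0(\Phi_s(x))$. If the forward orbit of $x$ is not relatively compact, then $\ell(x)=\infty$. Otherwise the orbit accumulates at a zero of $X$, and $\ell(x)$ is the value of $f_0$ there. So $\ell$ does not depend on $\mu_0$. As $c_x(q)$ is constant along orbits, $q$ is admissible if and only if $c_x(q)\geq\ell(x)$ whenever $X(x)\neq0$. Finally, $\ell(x)>f_0(x)$ at such points.
\end{proof}

\section{Proof of Theorem \ref{A}}\label{proofA}

\subsection{Construction of the cone potential}
Let $(M,g,X)$ be a complete expander and let $\mu=e^f\omega^n$. By \eqref{gradf}, $e^{-s}f\circ\Phi_s$ decreases to a function $q=q_g\geq0$. This function is $JX$-invariant and satisfies $q\circ\Phi_s=e^sq$. For $0<t\leq1$, set
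\[
\varphi_t=t\log\frac{\Phi_{-\log t}^*\mu}{\mu}=t\int_0^{-\log t}f\circ\Phi_s\,ds\geq0.
\]
Then
\begin{equation}\label{flow}
\omega(t)=t\omega+\ddb\varphi_t,\qquad\partial_t\varphi_t=\log\frac{\omega(t)^n}{t^n\mu}.
\end{equation}
The quotient $\varphi_t/(1-t)$ is the mean of $e^{-s}f\circ\Phi_s$ over $[0,-\log t]$ with respect to $e^sds$. Hence
\begin{equation}\label{monotone}
\frac{\varphi_t}{1-t}\searrow q\quad\text{as }t\searrow0.
\end{equation}
It follows that $q$ is $\epsilon\omega$-psh for all $\epsilon>0$, hence psh, and that $\omega(t)\to\ddb q$. This proves (a).

By \eqref{monotone} and Dini's argument, $\sup_K\varphi_t\to\sup_Kq$ for compact $K$. Lemma \ref{schwarz} therefore gives
\begin{equation}\label{upper}
\log\frac{h^*\mu}{\nu}\leq\sup_{K_h}q\quad\text{for every test map }h.
\end{equation}

\subsection{Integrability}
We have $\Phi_s^*\mu\geq e^{sf}\mu$ for $s\geq0$. If $q\equiv0$, then \eqref{upper} applied to $\Phi_s\circ h$ forces $f\equiv0$, and (b) holds. Suppose then that $q\not\equiv0$ and $0<z<f(x)$. We work in a neighbourhood of $x$ on which $f>z$.

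Take $\sigma_j$ as in \ref{P1} and put $q_k=(\sum|\sigma_j|^2)^{1/k}\geq q$. Let $\varpi$ be a log resolution of the ideal $(\sigma_j)$. For a component $F$ of the zero divisor of the pulled-back ideal, let $kB_F$ be its multiplicity, and let $A_F-1$ be the order of the Jacobian of $\varpi$ along $F$. Choose a small chart containing $\overline{\B}$, centred at a general point of $F=\{y_1=0\}$, and set $h_\delta(y)=\varpi(\delta y_1,y_2,\ldots,y_n)$ for $0<\delta<1$. Then $q\leq C\delta^{2B_F}$ on $K_{h_\delta}$. Apply \eqref{upper} to $\Phi_s\circ h_\delta$ with $e^s=\delta^{-2B_F}$, and evaluate at $(\frac12,0,\ldots,0)$. This gives
\[
\delta^{-2zB_F}\delta^{2A_F}\leq C,
\]
with $C$ independent of $\delta$. So $zB_F\leq A_F$ for every $F$. By the change of variables formula, $q_k^{-c}$ is integrable near $x$ for all $0<c<z$. Since $(q_k/q)^k$ is integrable, H\"older's inequality shows that $q^{-c'}$ is integrable near $x$ when $1/c'=1/c+1/k$. Letting $k\to\infty$ and $c,z\to f(x)$ proves (b).

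\subsection{Uniqueness}
If two psh functions have the same $\ddb$, then they differ by a pluriharmonic function. Part (c) therefore follows by applying the next proposition in both directions and taking $\ddb\log$.

\begin{prop}\label{comparison}
Let $(M,g_j,X_j)$, $j=1,2$, be complete expanders, with $\mu_j=e^{f_j}\omega_j^n$ and cone potentials $q_j$. If $q_1\leq q_2+b$ with $b$ pluriharmonic, then $\mu_1\leq e^b\mu_2$.
\end{prop}

\begin{proof}
Fix $\epsilon\in(0,1)$ and put $\tau=\epsilon+(1-\epsilon)t$. On $M\times(0,1]$, define
\[
u=(1-\epsilon)\Big(\varphi^1_t+t\log\frac{\mu_1}{\mu_2}-b\Big)-\varphi^2_\tau,
\]
where superscripts refer to the two solitons. By \eqref{flow},
\[
\omega_2(\tau)+\ddb u=(1-\epsilon)\omega_1(t)+\epsilon\omega_2,\qquad
\partial_tu=(1-\epsilon)\log\frac{\tau^n\omega_1(t)^n}{t^n\omega_2(\tau)^n}.
\]
Write $\Delta=\Delta_{\omega_2(\tau)}$. The arithmetic-geometric mean inequality yields
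\begin{equation}\label{subsol}
\partial_tu\leq n\log\Big(1+\frac{(\Delta u)_+}{n}\Big)+E(t),\qquad E(t):=n\log\Big(1+\frac{\epsilon}{(1-\epsilon)t}\Big).
\end{equation}
By \eqref{monotone}, $\varphi^2_\epsilon\geq(1-\epsilon)q_2$, and $\varphi^1_t\leq\varphi^1_{t_0}/(1-t_0)$ for $t\leq t_0<1$. Hence
\begin{equation}\label{initial}
\limsup_{(y,t)\to(x,0)}u(y,t)\leq(1-\epsilon)(q_1-b-q_2)(x)\leq0\quad\text{for all }x\in M.
\end{equation}

Let $d$ be the $g_2$-distance from a fixed point. We know that $|X_2|\leq C(1+d)$. For $d\geq2$, the second variation formula along a minimal geodesic $\gamma$, together with $\Ric(g_2)=\nabla^2f_2-g_2$, gives
\[
\Delta_{g_2}d\leq C-\int_1^d\Ric(g_2)(\dot\gamma,\dot\gamma)\leq C'(1+d)
\]
in the barrier sense. So $\rho_0=\log(1+d^2)$ has bounded gradient, bounded derivative along $X_2$, and Laplacian bounded above. Put
\[
\rho(x,t)=\rho_0(\Phi^2_{-\log\tau}(x))+C_\epsilon t.
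\]
This function is non-negative and proper on $M\times[0,1]$. Since $\tau\geq\epsilon$, for large $C_\epsilon$ it satisfies $\partial_t\rho\geq0$, $|\nabla\rho|^2_{g_2(\tau)}\leq C_\epsilon$, and $\Delta\rho\leq C_\epsilon$. By Calabi's trick, we may treat $\rho$ as smooth at the maximum point below.

For $R\geq1$ and $\delta>0$, let $\eta=1-\rho/R$ and consider
\[
G=u+2nt\log\eta-\int_0^tE-\delta t\quad\text{on }\{\eta>0,\ 0<t\leq1\}.
\]
Suppose that $\sup G>0$. By \eqref{initial}, a maximising sequence cannot approach $t=0$. It then cannot approach $\eta=0$ either, so the supremum is attained. At that point,
\[
\partial_tu\geq-2n\log\eta+E+\delta,\qquad\Delta u\leq-2nt\,\Delta\log\eta\leq\frac{4nC_\epsilon}{R\eta^2}.
\]
Inserting these in \eqref{subsol} gives $\delta\leq n\log(\eta^2+4C_\epsilon/R)$. As $\eta\leq1$, this is false for large $R$. Hence $G\leq0$ for large $R$. Setting $t=1$, and letting $R\to\infty$ and then $\delta\to0$, we obtain
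\[
(1-\epsilon)\Big(\log\frac{\mu_1}{\mu_2}-b\Big)\leq\int_0^1E(t)\,dt.
\]
The right-hand side tends to zero with $\epsilon$.
\end{proof}

\section{Proof of Theorem \ref{B}}\label{proofB}

If $(M,g,X)$ is a complete non-compact expander with proper potential, then $\mu_0=e^f\omega^n$ makes $(M,X)$ a polarised pair. By Theorem \ref{A} and Lemma \ref{pairs}(iii), $q_g$ is admissible and determines $g$. It remains to prove the following.

\begin{theorem}\label{existence}
Let $q$ be a cone potential on a polarised pair $(M,X)$, and suppose that $q$ has arbitrarily large good values. Then $q=q_g$ for a complete expander $(M,g,X)$ with proper potential.
\end{theorem}

\subsection{Symplectic cuts}
Fix a regular value $z>\min f_0$. As $JX$ need not generate a circle action, we replace the cut of $M$ at level $z$ by a transversely K\"ahler foliation, in the spirit of \cite{EK}.

On $M\times\C$, consider the torus $\hat T=T\times S^1$, the flow $\hat\Phi_s(x,w)=(\Phi_s(x),e^{s/2}w)$ with generator $\hat V$, and the function $\hat f=f_0+|w|^2$. The level set $S=\{\hat f=z\}$ is a compact hypersurface transverse to $\hat V$. Let $N\cong S\times\R$ be the union of the orbits that meet $S$, and define $\mathsf{s}:N\to\R$ by $\hat\Phi_{\mathsf{s}(x,w)}(x,w)\in S$. Note that $(x,1)\in N$ if and only if $x\in M_z$. On $N$, set
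\[
\varrho(x,w)=\min_{s\in\R}\Big\{\int_0^s(f_0(\Phi_\sigma(x))-z)\,d\sigma+e^s|w|^2\Big\},\qquad\theta=\omega_0+\ddb\varrho.
\]
The minimum is attained at $s=\mathsf{s}(x,w)$, so $\varrho$ is smooth. On $M_z$, put
\[
\mu_z=e^{\varrho(\cdot,1)}\mu_0,\qquad\omega_z=\omega_{\mu_z},\qquad f_z=f_{\mu_z}.
\]

We identify a $T$-invariant function $u$ on $M_z$ with the function $u(\Phi_{-\log|w|^2}(x))$ on $N\setminus\{w=0\}$, which is invariant under $\hat\Phi$ and $\hat T$. Let $\mathcal{B}_z$ be the space of those $u$ that extend smoothly to $N$. Restriction identifies $\mathcal{B}_z$ with $C^\infty(S)^{\hat T}$. A $T$-invariant function $Q$ with $Q\circ\Phi_s=e^sQ$ is identified with $Q(x)/|w|^2$. The field $V$ commutes with $\hat\Phi$ and $\hat T$, so it descends to $S\cong N/\hat\Phi$ and acts on $\mathcal{B}_z$. The induced field vanishes on $\{w=0\}$, where $V=\hat V$.

\begin{lemma}\label{cut}
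The form $\theta$ is invariant under $\hat\Phi$ and $\hat T$. It is semi-positive, with kernel spanned by $\hat V$ and $J\hat V$. The volume form $\mu_z$ is positively curved, and:
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $z-f_z=|w|^2$ on $S$, so that $f_z\in\mathcal{B}_z$, and $f_z:M_z\to[0,z)$ is proper;
\item $\log(\mu_z/\omega_z^n)+(z+1)\log(z-f_z)\in\mathcal{B}_z$;
\item $\log(\mu_z/\mu_0)+\int_{-\infty}^0(f_0\circ\Phi_s-z)_+\,ds$ is bounded on $M_z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Translating $s$ in the definition shows that $\hat V\varrho=z-f_0$. Hence $\mathcal{L}_{\hat V}\theta=0$, and $\hat T$-invariance is clear. Near $S$, Taylor expansion in $s$ gives
\[
\varrho=|w|^2-\frac{(\hat f-z)^2}{2\hat V\hat f}+O(|\hat f-z|^3).
\]
With $\hat\omega=\omega_0+idw\wedge d\bar w$, we have $\hat V\hat f=|\partial\hat f|^2_{\hat\omega}$. So $\theta=\hat\omega-i\partial\hat f\wedge\bar\partial\hat f/|\partial\hat f|_{\hat\omega}^2$ along $S$, which proves the assertions about $\theta$. The hypersurface $M_z\times\{1\}$ is transverse to the kernel, and $\theta$ restricts to $\omega_z$ on it. Thus $\omega_z>0$.

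(i) Differentiating at the minimiser gives $f_z(x)=f_0(\Phi_{\mathsf{s}(x,1)}(x))=z-e^{\mathsf{s}(x,1)}$, which is the stated formula. It also shows that $\{f_z\leq z-\delta\}=\Phi_{-\log\delta}(\{f_0\leq z-\delta\})$, and this set is compact.

(ii) The form $\Omega=e^\varrho\,\iota_{J\hat V}\iota_{\hat V}(\mu_0\wedge idw\wedge d\bar w)$ is a positive multiple of $\theta^n$, and it restricts to a constant multiple of $\mu_z$ on $M_z\times\{1\}$. We have $\mathcal{L}_{\hat V}\Omega=(z+1)\Omega$ and $\hat V\mathsf{s}=-1$. So $\log(\Omega/\theta^n)+(z+1)\mathsf{s}$ is smooth and invariant on $N$.

(iii) Let $I\geq0$ denote the integral in the statement. Then $-I$ is the minimum of $\int_0^s(f_0\circ\Phi_\sigma-z)\,d\sigma$ over $s\leq0$. For $s\geq0$, the expression defining $\varrho(x,1)$ is at least $e^s-zs\geq-C$. Hence $-I-C\leq\varrho(x,1)\leq-I+1$.
\end{proof}

Thus $\theta$ is a transverse K\"ahler form for the holomorphic foliation of $N$ spanned by $\hat V$ and $J\hat V$. As $S$ is compact, there are finitely many holomorphic embeddings of the closed ball $\overline{B}_3\subset\C^n$ into $N$, transverse to the foliation, such that every orbit of $\hat\Phi\times\hat T$ meets the image of one of the concentric balls $B_1$. We call these \emph{transverse charts}. Working in them, we see that $\omega_z$ has bounded curvature, and that $\ddb F$ is bounded with respect to $\omega_z$ for every $F\in\mathcal{B}_z$.

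\begin{lemma}\label{chernlu}
Let $\mu=e^u\mu_z$ be positively curved on $M_z$ and let $\Lambda=\tr_\omega\omega_z$. Wherever $\rho_\omega-\ddb f\geq-\omega-B\omega_z$, we have
\[
\Delta_V(\log\Lambda-Au)\geq\Lambda-C(1+f),
\]
where $A,C>0$ depend only on $\mu_z$ and the constant $B\geq0$.
\end{lemma}

\begin{proof}
The Chern-Lu inequality \cite{Lu} states that $\Delta_\omega\log\Lambda\geq\Lambda^{-1}\langle\rho_\omega,\omega_z\rangle_\omega-C\Lambda$, where $C$ depends on an upper bound for the bisectional curvature of $\omega_z$. By \eqref{basic}, $V\Lambda=-\langle\ddb f,\omega_z\rangle_\omega+\tr_\omega\ddb f_z$. Hence $\Delta_V\log\Lambda\geq-C(\Lambda+1)$. On the other hand, $\Delta_Vu=n-\Lambda+f-f_z$ and $f_z\geq0$. Take $A=C+1$.
\end{proof}

The next equation is of the type studied by Zhu \cite{Zhu}, but with a favourable sign.

\begin{prop}\label{solve}
For every $F\in\mathcal{B}_z$, there is $u\in\mathcal{B}_z$ such that $\theta+\ddb u$ is transversely K\"ahler on $N$ and
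\[
(\omega_z+\ddb u)^n=e^{u-Vu+F}\omega_z^n.
\]
\end{prop}

\begin{proof}
Replace $F$ by $tF$ with $t\in[0,1]$, and use the continuity method in the $\hat T$-invariant H\"older spaces on $S$, starting from $u=0$. Write $\omega=\omega_z+\ddb u$ and $f=f_z+Vu$.

The linearised operator is $\Delta_V-1$. Choose a $\hat T$-invariant one-form $\alpha$ on $S$ with $\alpha(J\hat V)=1$, and add $\alpha^2$ to the transverse metric of $\theta+\ddb u$. The Laplacian $\Delta_S$ of the resulting Riemannian metric on $S$ equals $2\Delta_\omega$ on invariant functions. The elliptic operator $\frac12\Delta_S+V-1$ is invertible by the maximum principle, and it commutes with $\hat T$. This gives openness.

For closedness, the maximum principle on $S$ gives $|u|\leq\sup|F|$. An extremum of $f$ on $S$ either lies on $\{w=0\}$, or corresponds to a critical point of $f$ in $M_z$, that is, to a zero of $X$. In both cases $f=f_z$ there. Hence $0\leq f\leq z$, and $\omega^n/\omega_z^n$ is bounded above and below. Next,
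\[
\rho_\omega-\ddb f=-\omega+\omega_z+\rho_{\omega_z}-\ddb(f_z+tF)\geq-\omega-B\omega_z.
\]
The inequality of Lemma \ref{chernlu} extends to $S$ by continuity, and the maximum principle bounds $\Lambda$. So $\omega$ is uniformly equivalent to $\omega_z$. Estimates of all orders follow from \ref{P5} in the transverse charts.
\end{proof}

\subsection{A penalised equation}
Let $Z\geq1$ be a regular value with $Z>\min f_0$. For functions of $t\geq0$, write $D=t\frac{d}{dt}$, and put
\[
\chi(t)=Z\log(1+t/Z),\qquad P(t)=\chi-D\chi+\log(1+t/Z).
\]
With $\varsigma=t/Z$, we have $D\chi=t/(1+\varsigma)$ and
\[
DP=\frac{Z\varsigma^2}{(1+\varsigma)^2}+\frac{\varsigma}{1+\varsigma},\qquad0\leq D^2P\leq2DP.
\]
In particular, $P$ and $DP$ are bounded by absolute constants for $t\leq2\sqrt Z$. Fix a smooth non-decreasing function $\beta$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$, and let $\psi(t)=\beta(t/\sqrt Z)P(t)$. Then $\psi$ is non-negative and non-decreasing, and there is an absolute constant $\kappa_0$ with
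\begin{equation}\label{psi}
P-\kappa_0\leq\psi\leq P,\qquad D^2\psi\leq2D\psi+\kappa_0.
\end{equation}

Let $Q\geq q$ be a smooth positive $T$-invariant function on $\Sigma_Z$. Extend it by $Q\circ\Phi_s=e^sQ$ to the orbits that meet $\Sigma_Z$. The rest of $M_Z$ is the compact invariant set $\bigcap_s\Phi_s(\{f_0\leq Z\})$. There $q=0$, and we set $Q=0$. Then $Q$ is continuous on $M_Z$, smooth where it is positive, and $Q\geq q$. Define the smooth function $\Psi=\psi(Q)$.

\begin{prop}\label{penalised}
There is a positively curved $\mu$ on $M_Z$, with $\log(\mu/\mu_Z)$ bounded, such that $\mu=e^{f+\Psi}\omega^n$. It satisfies
\begin{equation}\label{Vf}
Vf\leq2f+\kappa_0,
\end{equation}
and for every test map $h$ into $M_Z$,
\begin{equation}\label{upperZ}
\log\frac{h^*\mu}{\nu}\leq\sup_{K_h}\Big(Q+2\sqrt{Q/Z}\Big).
\end{equation}
\end{prop}

\begin{proof}
We use the cut at level $Z$. Near $\{w=0\}$ in $S$,
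\[
\Psi+(Z+1)\log(Z-f_Z)=(Z+1)\log\big(|w|^2+Q(x)/Z\big)-\frac{Q(x)}{|w|^2+Q(x)/Z},
\]
which is smooth. By Lemma \ref{cut}, $F=\log(\mu_Z/\omega_Z^n)-f_Z-\Psi$ lies in $\mathcal{B}_Z$. Proposition \ref{solve} provides $u$, and $\mu=e^u\mu_Z$ solves the stated equation.

By Lemma \ref{identities} and \eqref{psi}, $\Delta_V(Vf-2f)\geq Vf-2f-\kappa_0$. As $Vf-2f\in\mathcal{B}_Z$, the maximum principle on $S$ gives \eqref{Vf}.

Since $f$ is bounded, the first term on the right in Lemma \ref{schwarz} vanishes. For the second, use $\psi\leq P$ and $\log(1+\varsigma)\leq\sqrt\varsigma$ to get
\[
\int_0^\infty e^{-s}\psi(e^st)\,ds\leq\chi(t)+\int_0^\infty e^{-s}\log(1+e^st/Z)\,ds\leq t+2\sqrt{t/Z}.\qedhere
\]
\end{proof}

\subsection{A priori estimates}
Now fix a good value $z$. In this subsection, $S$ and $\theta$ refer to the cut at level $z$. Set
\[
H=(1+q)^{-z-1}\frac{\mu_z}{\omega_z^n}.
\]
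By Lemma \ref{cut}, $H$ is comparable on $S$ to $(|w|^2+q(x))^{-z-1}$. The flow $\hat\Phi$ identifies a neighbourhood of $\{w=0\}$ in $S$ with the product of $\Sigma_z$ and a disc, and changes $|w|^2+q$ by a bounded factor. Moreover, $\int_\C(|w|^2+q)^{-p(z+1)}=Cq^{1-p(z+1)}$. Since $z$ is good and $\Sigma_z$ is compact, it follows that $H\in L^p(S)$ for some $p>1$. This is where the integrability of $q$ enters the proof.

\begin{prop}\label{lower}
For all sufficiently large $Z$, the volume form $\mu$ of Proposition \ref{penalised} satisfies
\[
\log\frac{\mu}{\mu_z}\geq\max\{0,\chi(q)-C\sqrt q\}-C\quad\text{on }M_z.
\]
The constant $C$ depends only on $\mu_0$, $z$, $p$, and a bound for $\|H\|_{L^p(S)}$. In particular, it is independent of $Z$ and $Q$.
\end{prop}

\begin{proof}
By \eqref{Vf}, there is an absolute constant $\kappa_1>1$ such that
\begin{equation}\label{semi}
f\circ\Phi_s\leq f+(\kappa_1-1)s(1+f)\quad\text{for }0\leq s\leq1.
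\end{equation}
Choose $t_*\geq1$ such that $a-\kappa_1\sqrt a\geq z+1$ for all $a\geq t_*/2$, and assume that $Z\geq t_*$. Then $D\chi\geq t_*/2$ on $[t_*,\infty)$. Define
\[
\lambda(t)=\chi-2\kappa_1\sqrt{D\chi}-(z+1)\log t\quad\text{for }t\geq t_*,
\]
and $\lambda(t)=\lambda(t_*)$ for $t\leq t_*$. For $t\geq t_*$,
\[
D\lambda=D\chi-\frac{\kappa_1\sqrt{D\chi}}{1+t/Z}-z-1\geq0,\qquad D^2\lambda\geq\frac{D\chi-\kappa_1\sqrt{D\chi}}{1+t/Z}\geq0.
\]
So $\lambda$ is a convex non-decreasing function of $\log t$. Taking right derivatives at $t_*$ and using \eqref{psi}, we have for all $t\geq0$ that
\begin{gather}
0\leq D\lambda\leq\min\{D\chi,\,Z-z-1\},\label{slope}\\
\lambda-D\lambda+\kappa_1\sqrt{D\chi}\leq\psi-(z+1)\log(1+t)+C.\label{ode}
\end{gather}
Also $\lambda\geq\max\{0,\chi-C\sqrt t\}-C$. It therefore suffices to bound from below the lower semi-continuous function
\[
u=\log(\mu/\mu_z)-\lambda(q).
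\]

\begin{claim}\label{claim1}
The function $u$ tends to $+\infty$ at infinity in $M_z$. In particular, it attains its minimum $m$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim1}]
In this proof, the $O(1)$ terms may depend on $Z$ and $Q$. For $\zeta\geq z$, let $\tau_\zeta(x)\geq0$ be the time taken by the backward orbit of $x$ to enter $\{f_0\leq\zeta\}$. This is non-increasing in $\zeta$. Lemma \ref{cut}(iii), applied at the levels $z$ and $Z$, gives
\[
\log(\mu/\mu_z)=\int_z^Z\tau_\zeta\,d\zeta+O(1).
\]
By homogeneity, $q\leq e^{\tau_Z}\sup_{\{f_0\leq Z\}}q$. So $\lambda(q)\leq(Z-z-1)\tau_Z+O(1)$ by \eqref{slope}, and $u\geq\int_z^{z+1}\tau_\zeta\,d\zeta-O(1)$. Choose $\delta\in(0,1)$ such that $[z,z+\delta]$ consists of regular values. Then $\tau_{z+\delta}\geq\tau_z-O(1)$, whence $u\geq\delta\tau_z-O(1)$. Finally, $\{\tau_z\leq s\}=\Phi_s(\{f_0\leq z\})$ is a compact subset of $M_z$.
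\end{proof}

\begin{claim}\label{claim2}
On $\{u\leq m+1\}$, we have $\omega^n\leq Ce^mH\omega_z^n$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim2}]
At a point of this set, \eqref{basic}, \eqref{semi}, the inequality $f_z\geq0$, and the convexity of $\lambda$ give
\[
-1\leq u\circ\Phi_s-u\leq s\big(f-D\lambda(q)\big)+(\kappa_1-1)s^2(1+f),\qquad0\leq s\leq1.
\]
Taking $s=(1+f)^{-1/2}$, we find that $D\lambda(q)\leq f+\kappa_1\sqrt{1+f}$. If $f\leq D\chi(q)$, then this implies
\[
f\geq D\lambda(q)-\kappa_1\sqrt{D\chi(q)}-\kappa_1.
\]
If $f>D\chi(q)$, then the same inequality holds by \eqref{slope}. Since $\Psi\geq\psi(q)$, we conclude from \eqref{ode} that
\[
\omega^n=e^{u+\lambda(q)-f-\Psi}\mu_z\leq Ce^m(1+q)^{-z-1}\mu_z.\qedhere
\]
\end{proof}

We finish with a local comparison at the minimum, as in Ko{\l}odziej's approach to uniform estimates. Choose a transverse chart $B_3$ with $u(y_0)=m$ for some $y_0\in B_1$. There $\theta=\ddb\phi$, with $\phi-\epsilon|y|^2$ psh for a uniform $\epsilon\in(0,1)$. As $H$ is constant along leaves, its $L^p$-norm on the chart is controlled by $\|H\|_{L^p(S)}$. By \ref{P4}, there is a psh function $v$ on $B_3$ with $(\ddb v)^n=H\theta^n$ and $-A\leq v\leq0$. Put $\delta=\epsilon/(4A)$, and on $B_3\setminus\{w=0\}$ define
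\[
\phi_1=\phi+\log(\mu/\mu_z),\qquad\phi_2=\phi-\epsilon|y-y_0|^2+\lambda(q)+\delta v+m+\frac\epsilon2.
\]
Here $\lambda(q)$ stands for $\lambda(q(x)/|w|^2)$, which is psh because $\log q$ is. So $\phi_1$ and $\phi_2$ are locally bounded and psh, and
\[
\phi_1-\phi_2=u-m+\epsilon|y-y_0|^2-\delta v-\frac\epsilon2.
\]
The set $U=\{\phi_1<\phi_2\}$ contains $y_0$. It has positive measure, by the continuity of $\phi_1$ and the submean inequality for $\phi_2$ at $y_0$. It is contained in $\{u\leq m+1\}\cap\{|y-y_0|<1\}$, so it is relatively compact in $B_3\setminus\{w=0\}$ by Claim \ref{claim1}. Now \ref{P3} and Claim \ref{claim2} give
\[
\delta^n\int_UH\theta^n\leq\int_U(\ddb\phi_2)^n\leq\int_U(\ddb\phi_1)^n\leq Ce^m\int_UH\theta^n.
\]
Hence $m\geq-C$.
\end{proof}

The second order estimate is localised by means of the soliton potential.

\begin{lemma}\label{second}
Let $\mu=e^u\mu_z$ be positively curved on $M_z$, with $u\geq-B$ and satisfying \eqref{Vf}. Let $R\geq1$. Suppose that $\{x\in M_z:f(x)<R\}$ is relatively compact in $M_z$, and that \eqref{MA} holds on this set. Then on this set,
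\[
(1-f/R)^2\tr_\omega\omega_z\leq Ce^{Au+f},
\]
where $A$ and $C$ depend only on $\mu_z$ and $B$.
\end{lemma}

\begin{proof}
Put $\eta=1-f/R$. As $\Delta_Vf=f$, we have
\begin{equation}\label{cutoff}
\Delta_V\log\eta=-\frac{f}{R\eta}-\frac{Vf}{R^2\eta^2}\geq-\frac{C}{\eta^2}.
\end{equation}
The function $G=\log\Lambda-Au-f+2\log\eta$ attains its maximum in $\{f<R\}$. There Lemma \ref{chernlu} gives $0\geq\Lambda-C(1+f)-C\eta^{-2}$, so that $\eta^2\Lambda\leq Ce^f$. Hence $\max G\leq C+AB$.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{existence}}
Take regular values $Z_j\to\infty$ and continuous functions $q_j>q$ on $M$ decreasing to $q$. On $\Sigma_{Z_j}$, the function $q$ is a decreasing limit of smooth positive $T$-invariant functions. Their extensions to $M_{Z_j}$ are continuous and decrease to $q$. By Dini's argument, one of them, say $Q_j$, satisfies $Q_j\leq q_j$ on $\{f_0\leq Z_j\}$. Then
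\[
\sup_KQ_j\to\sup_Kq\quad\text{for every compact }K\subset M.
\]
Let $\tilde\mu_j$ be given by Proposition \ref{penalised} for $(Z_j,Q_j)$, with associated $\tilde\omega_j$ and $\tilde f_j$. As $\psi=0$ on $[0,\sqrt{Z_j}]$, the form $\tilde\mu_j$ solves \eqref{MA} on any given compact set once $j$ is large. The sets $M_z$ with $z$ good exhaust $M$. So \eqref{upperZ} and Proposition \ref{lower} show that $\log(\tilde\mu_j/\mu_0)$ is locally uniformly bounded. The same holds for $\tilde f_j$, because
\begin{equation}\label{fbound}
0\leq\tilde f_j\leq\log(\Phi_1^*\tilde\mu_j/\tilde\mu_j).
\end{equation}

\begin{claim}\label{claim3}
For every good $z$, there is a compact set $K_z\subset M_z$ such that $\tilde f_j\geq z-2$ on $M_z\setminus K_z$ for all large $j$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim3}]
Choose $\delta\in(0,1)$ such that $[z-\delta,z]$ contains no critical value of $f_0$, and let $K=\{f_z\leq z-\delta\}$. By Lemma \ref{pairs}(i), every point of $M_z\setminus K$ has the form $\Phi_s(x)$ with $s>0$ and $f_z(x)=z-\delta$. The function $\log(\tilde\mu_j/\mu_z)$ is uniformly bounded below on $M_z$ and above on $K$. Hence
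\[
s\tilde f_j(\Phi_s(x))\geq\log\frac{\Phi_s^*\tilde\mu_j}{\tilde\mu_j}(x)\geq\log\frac{\Phi_s^*\mu_z}{\mu_z}(x)-C\geq(z-1)s-C.
\]
Take $K_z=\Phi_C(K)$.
\end{proof}

Given a compact set, choose a good $z\geq3$ so large that the set lies in $M_z$ and $\tilde f_j\leq\frac12(z-2)$ on it. By Claim \ref{claim3}, Lemma \ref{second} applies with $R=z-2$ for large $j$, and it bounds $\tilde\omega_j$ from below on this set. Since $\tilde\omega_j^n=e^{-\tilde f_j}\tilde\mu_j$, we also get an upper bound. By \ref{P5}, a subsequence of $\tilde\mu_j$ converges in $C^\infty_{\mathrm{loc}}(M)$ to a positively curved solution $\mu$ of \eqref{MA}.

As $M_z$ is dense, Claim \ref{claim3} gives $f\geq z-2$ on $M\setminus K_z$. So $f$ is proper. By \eqref{Vf}, $\sqrt{1+f}$ has bounded gradient. Hence $g$ is complete.

It remains to identify $q_g$, which equals $\lim_{s\to\infty}e^{-s}\log(\Phi_s^*\mu/\mu)$ by \eqref{monotone}. Passing to the limit in \eqref{upperZ} and Proposition \ref{lower}, we obtain
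\begin{equation}\label{twosided}
\log\frac{h^*\mu}{\nu}\leq\sup_{K_h}q,\qquad\qquad\log\frac{\mu}{\mu_z}\geq q-C\sqrt q-C\quad\text{on }M_z,
\end{equation}
for every test map $h$ and every good $z$, with $C$ as in Proposition \ref{lower}. Apply the first inequality to $\Phi_s\circ h$, where $h$ is a coordinate ball centred at $x$. This gives $q_g(x)\leq\sup_{K_h}q$, and shrinking the ball gives $q_g(x)\leq q(x)$. Next choose a good $z$ with $x\in M_z$. Since $f_z\geq0$,
\[
\log\frac{\Phi_s^*\mu}{\mu}(x)\geq\log\frac{\mu}{\mu_z}(\Phi_s(x))-\log\frac{\mu}{\mu_z}(x)\geq e^sq(x)-O(e^{s/2}).
\]
So $q_g(x)\geq q(x)$. This proves Theorem \ref{existence}, and with it Theorem \ref{B}.\qed

\section{Classification results on cones and on $\C^n$, and an example}\label{applications}

\subsection{Proof of Corollary \ref{C}}
(a) Outside a compact set, $\nabla^2f\geq\epsilon g$. Integrating along minimal geodesics shows that $f$ is proper. So $(M,X)$ is a polarised pair and $M$ is $1$-convex. As in \cite{CDS}, consider the Remmert reduction $\pi:M\to Y$ \cite{Gra}. Here $Y$ is a normal Stein space with $\mathcal{O}(Y)=\mathcal{O}(M)$, and $\pi$ is proper and is an isomorphism over the complement of a finite set. The flow $\Phi$ descends to $Y$.

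The eigenfunctions of $T$ span a dense subspace of $\mathcal{O}(M)$. Each of them satisfies $\sigma\circ\Phi_s=e^{bs/2}\sigma$ for some real $b$. Backward orbits converge, so $b\geq0$. If $b=0$, then $\sigma$ is constant on the basin of the minimum set by Lemma \ref{pairs}(i), and hence on $M$. Thus non-constant eigenfunctions have positive weight and vanish on the zero set of $X$. It follows that $\pi$ maps this zero set to a single point $o$, and that all backward orbits in $Y$ converge to $o$. In particular, $o$ is the only fixed point, so $\pi$ is an isomorphism over $Y\setminus\{o\}$.

By density, finitely many non-constant eigenfunctions span the cotangent space at $o$. They define an equivariant map $\iota:Y\to\C^k$ that is an embedding near $o$. Flowing backwards shows that $\iota$ is injective, and is a local embedding everywhere. It is also proper, because $|\iota\circ\pi|$ is positive on a high level set of $f$ and grows exponentially along the flow. The space $\C^k\setminus\{0\}$ carries a K\"ahler cone metric whose radial vector field is the linear field with these positive weights, namely the cone over a weighted Sasaki sphere \cite[Chapter 7]{BG}. Its restriction makes $Y$ a K\"ahler cone with $d\pi(X)=r\partial_r$. Finally, $\mu^{-1}$ is a metric on $K_M$ with curvature $\omega>0$, so $K_M$ is $\pi$-ample.

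(b) The complexified torus generated by the Reeb field lifts to $M$ \cite[Section 2.3]{CDS}. Choose eigenfunctions $h_j$, of weights $b_j>0$, embedding $C_0$ in an affine space. Since $K_M$ is $\pi$-ample, there are finitely many eigensections $\sigma_l$ of some $mK_M$, without common zeros, which together with the $h_j$ embed $M$ in the product of a projective space and an affine space. Then
\[
\mu_0=e^{\sum|h_j|^2}\Big(\sum|\sigma_l|^2\Big)^{1/m}
\]
is positively curved, and $f_0-\sum b_j|h_j|^2$ is bounded. So $(M,X)$ is a polarised pair.

A cone potential on $C_0\setminus\{o\}$ is $O(r^2)$, and so extends uniquely, by zero, to a cone potential on $M$. Along every orbit outside $\pi^{-1}(o)$ we have $f_0\to\infty$. So an admissible $q$ has $c_x(q)=\infty$ outside $\pi^{-1}(o)$. Conversely, if this holds, then all large $z$ are good. The result follows from \ref{P2}, Theorem \ref{B}, and Theorem \ref{existence}.

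(c) In this case $\ddb q_g$ is a K\"ahler cone metric with radial function $\tilde r=\sqrt{2q_g}$ and $\tilde r\partial_{\tilde r}=X$. By \cite[Corollary B]{CDS}, there is a complete expander $(M,g',X)$ with quadratic curvature decay with derivatives that differs from this cone metric by $O(\tilde r^{-2})$. Its potential is $\frac12|X|_{g'}^2+n+\frac12R_{g'}=q_g+O(1)$. So $q_{g'}=q_g$, and $g=g'$ by Theorem \ref{A}(c).\qed

\subsection{Proof of Theorem \ref{D}}
Let $a=\sum a_j$. The volume form $\mu_0=e^{|y|^2}dy$ has $f_0=a+\sum a_j|y_j|^2$. So $(\C^n,X)$ is a polarised pair, and $M_z=\C^n$ for all $z>a$. Since $\Phi_s^*dy=e^{as}dy$, the volume of $\{q<1\}$ is the integral of $q^{-a}$ over the unit sphere against a smooth positive measure. By \ref{P2}, this is finite if and only if some $z>a$ is good for $q$.

For a complete expander we have $f>f(0)=a$ away from the origin. So $\{q_g<1\}$ has finite volume by Theorem \ref{A}(b). Injectivity is Theorem \ref{A}(c).

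Conversely, let $z>a$ be good for $q$. The cone potentials $q_k=q+\frac1k\sum|y_j|^{2/a_j}$ are admissible. Let $\tilde\mu_k$ be the corresponding solutions of \eqref{MA} from Theorem \ref{existence}. They satisfy \eqref{twosided} with $q_k$ in place of $q$. As $q_k\geq q$, the constant $C$ there is independent of $k$ for our fixed $z$. Their potentials are proper, so Lemma \ref{second} applies for every $R$. Using \eqref{fbound} and \ref{P5} as before, we see that a subsequence converges smoothly to a positively curved solution $\mu$ of \eqref{MA} satisfying \eqref{twosided} for this $z$. Once $\mu$ is known to give a complete metric, the argument following \eqref{twosided} shows that its cone potential is $q$.

We prove completeness by a gradient estimate, following the method of Cheng-Yau and Mok-Yau \cite{CY,MY}. We work with $\tilde\mu_k$ and drop the index. All constants are independent of $k$. Since $V\log(\mu_z/dy)=f_z-a\to z-a>0$ at infinity, $\log(\mu_z/dy)$ is proper and bounded below. By \eqref{twosided}, we can choose $C$ such that
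\[
v:=\log(\mu/dy)+f+C\geq1+f,
\]
and $v$ is bounded below by a fixed exhaustion function. We have $\Delta_Vv=n-a+2f$ and $Vv=f-a+Vf$. By \eqref{gradf}, therefore,
\[
|\Delta_Vv|+|\nabla\Delta_Vv|+|Vv|\leq Cv.
\]
Let $G=|\nabla\log v|^2$. Then $\Delta_V\log v=v^{-1}\Delta_Vv-\frac12G$ and $\Delta_g\log v\leq C-G$. Apply \eqref{bochner} to $\log v$, using $\Ric-\nabla^2f=-g$ and $|\nabla^2\log v|^2\geq(\Delta_g\log v)^2/(2n)$. This gives
\[
\Delta_VG\geq\frac{G^2}{4n}-C-|\nabla G|\sqrt G.
\]
Let $\eta=1-f/R$ with $R\geq1$. At a positive maximum of $\eta^2G$ on the compact set $\{f\leq R\}$, we have $|\nabla\log G|=2|\nabla\log\eta|\leq C/\eta$. So by \eqref{cutoff},
\[
0\geq\Delta_V\log(\eta^2G)\geq\frac{G}{4n}-\frac CG-\frac{C\sqrt G}{\eta}-\frac{C}{\eta^2}.
\]
Hence $\eta^2G\leq C$, and letting $R\to\infty$ gives $|\nabla\log v|\leq C$. This bound passes to the limit as $k\to\infty$. The limit metric thus admits an exhaustion function with bounded gradient, and so it is complete.\qed

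\subsection{Proof of Corollary \ref{E}}
We use an infinite chain of rational curves of the kind that occurs in Hirzebruch's resolution of cusps \cite{Hir}. Infinite chains were used by Calderbank-Singer \cite{CS} to construct Einstein metrics of infinite topological type.

Define $v_j\in\mathbb{Z}^2$ for $j\in\mathbb{Z}$ by $v_0=(1,0)$, $v_1=(0,1)$, and $v_{j-1}+v_{j+1}=3v_j$. Put $\xi=v_0+v_1$ and $\gamma=\frac12(3+\sqrt5)$. Since $\gamma+\gamma^{-1}=3$, there are linear forms $\alpha_\pm$ on $\R^2$ with
\[
\alpha_\pm(v_j)=\frac{\gamma^{\pm j}}{1+\gamma^{\pm1}},\qquad\alpha_\pm(\xi)=1.
\]
So the $v_j$ lie in order on a branch of a hyperbola. Moreover, $\det(v_j,v_{j+1})=1$. The cones spanned by $v_j$ and $v_{j+1}$ therefore form a regular fan. Let $M$ be the associated toric surface, with affine charts $U_j\cong\C^2$ and invariant curves $D_j\cong\mathbb{P}^1$. It is simply connected, because $U_0$ is the complement of an analytic subset. The $D_j$ form a chain with $D_j^2=-3$. Every finite part of their intersection matrix is negative definite, so $b_2(M)=\infty$.

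Write $y^p=y_1^{p(v_0)}y_2^{p(v_1)}$ for an integral linear form $p$, and define $|y^p|$ by the same formula for real $p$. Let $X$ be the complete toric vector field with $y^p\circ\Phi_s=e^{sp(\xi)/2}y^p$. Define $p_j$ by $p_j(v_j)=p_j(v_{j+1})=1$. As $l$ varies, $p_j(v_l)$ runs through $\ldots,13,5,2,1,1,2,5,13,\ldots$. The form
\[
\sigma_j=y^{p_j}\frac{dy_1\wedge dy_2}{y_1y_2}
\]
has order $p_j(v_l)-1$ along $D_l$. So it is holomorphic on $M$, and non-zero precisely on $U_j$. The quotients $\sigma_{j\pm1}/\sigma_j$ are the standard coordinates on $U_j$. Hence for $\epsilon_j>0$ decaying fast enough,
\[
\mu_0=\sum_j\epsilon_j\,\sigma_j\wedge\bar\sigma_j
\]
is smooth and positively curved.

The function $f_0$ is the mean of the positive numbers $p_j(\xi)$ with weights $\epsilon_j\sigma_j\wedge\bar\sigma_j/\mu_0$, and $p_j(\xi)\to\infty$ as $|j|\to\infty$. If $f_0(x)\leq C$, then the finitely many indices with $p_j(\xi)\leq2C$ carry at least half of the weight. One of them has weight bounded below in terms of $C$, which confines $x$ to a compact subset of the corresponding $U_j$. So $f_0$ is proper, and $(M,X)$ is a polarised pair.

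Now let
\[
q=|y^{\alpha_+}|^2+|y^{\alpha_-}|^2.
\]
On each $U_j$, both terms are products of positive powers of the moduli of the coordinates. So $q$ is a continuous cone potential, and it is positive on the open orbit. The points $D_j\cap D_{j+1}$ are zeros of $X$. At any other point $x\in D_j$, we have $c_x(q)=1/\min_\pm\alpha_\pm(v_j)$, and $f_0(x)$ is a mean of $p_{j-1}(\xi)$ and $p_j(\xi)$. Write either of the forms $p_{j-1},p_j$ as $p=b_+\alpha_++b_-\alpha_-$. Then $b_\pm>0$, because $p(v_l)\to+\infty$ as $l\to\pm\infty$. Hence
\[
1=p(v_j)\geq(b_++b_-)\min_\pm\alpha_\pm(v_j)=\frac{p(\xi)}{c_x(q)}.
\]
Thus $q$ is admissible, and Theorem \ref{B} provides the required expander.\qed

\section{Concluding remarks}\label{conclusion}

The following questions are not settled here.
\begin{enumerate}[label=\arabic*.]
\item The convergence in Theorem \ref{A} is in the sense of currents. For which $q$ does the expander have a unique Gromov-Hausdorff tangent cone at infinity?
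\item Theorem \ref{D} describes the complete expanders with non-proper potential for positive diagonal vector fields on $\C^n$. By Theorem \ref{A}, the map $g\mapsto q_g$ is injective on the complete expanders of any polarised pair. What is its image?
\item We work on manifolds throughout. Does Theorem \ref{B} extend to varieties with canonical singularities? This would answer the question of Lott recorded in \cite[Section 7.2]{CDS}.
\end{enumerate}

\end{document}
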